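\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Theo}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Koro}[Def]{Corollary}
\newcommand{\lra}{\longrightarrow}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Tor}{{\rm Tor}}
\newcommand{\rad}{{\rm rad}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}

\begin{document}

{\Large\bf
\begin{center}
Stable equivalences of complete intersections and\\ blocks with one simple module
\end{center}
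\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}}

\renewcommand{\thefootnote}{}
\footnotetext{2020 Mathematics Subject Classification: 16G10, 20C20; 16S80, 18G65.}
\footnotetext{Keywords: stable equivalence of Morita type, quantum complete intersection, Auslander-Reiten conjecture, abelian defect group conjecture.}

\begin{abstract}
We show that a finite-dimensional local complete intersection, commutative or quantum, is determined up to Morita equivalence by its class under stable equivalences of Morita type. In particular, we obtain Brou\'e's abelian defect group conjecture, for every prime $p$, for the blocks with defect group $C_p\times C_p$ whose Brauer correspondent has one simple module.
\end{abstract}

\section{Introduction}

Derived equivalences and stable equivalences of Morita type are closely related. For self-injective algebras, the first kind yields the second \cite{Rickard}. In \cite{HX}, Hu and Xi construct derived equivalences from almost $\mathcal D$-split sequences, and observe that some of the resulting pairs of algebras are also stably equivalent of Morita type, while others are not. They point to Brou\'e's abelian defect group conjecture \cite{Broue} as the measure of how hard it is to prove that two given algebras are derived-equivalent. This conjecture predicts that a block of a finite group with abelian defect group is derived-equivalent to its Brauer correspondent.

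For the defect group $C_p\times C_p$, Rouquier has shown that the two blocks are stably equivalent of Morita type (see \cite{Rouquier1} and \cite[Appendix]{Linckelmann2}). So one is led to the following question: Given a self-injective algebra $A$, which algebras are stably equivalent of Morita type to $A$? There are good answers for representation-finite algebras \cite{Asashiba} and for some tame algebras, such as Brauer graph algebras \cite{CLLX}. In general, it is not even known whether such an algebra has as many non-projective simple modules as $A$. That it does is predicted by the Auslander-Reiten conjecture \cite{ARS}.

In this paper, we answer the question for two classes of algebras, most of whose members are wild. Let $k$ be an algebraically closed field of any characteristic. A \emph{local complete intersection} is a finite-dimensional algebra of the form $k[[x_1,\dots,x_s]]/(f_1,\dots,f_s)$. A \emph{quantum complete intersection} is an algebra
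$$k\langle x_1,\dots,x_s\rangle/(x_i^{a_i},\ x_jx_i-q_{ij}x_ix_j \mbox{ for } i<j)$$
with $a_i\ge 2$ and arbitrary $q_{ij}\in k^{\times}$. Our main result reads as follows.

\begin{Theo}\label{thm1}
Let $A\ne k$ be a local complete intersection or a quantum complete intersection, and let $B$ be an indecomposable finite-dimensional $k$-algebra. If $A$ and $B$ are stably equivalent of Morita type, then they are Morita equivalent.
\end{Theo}

Nothing is assumed about the simple modules, the gradings or the liftings of $B$. In particular, the Auslander-Reiten conjecture holds for these stable equivalences. We shall prove the theorem more generally for twists of smoothable Gorenstein algebras (Theorem \ref{twisted}).

The method also works over a complete discrete valuation ring, where it applies to blocks.

\begin{Theo}\label{thm2}
Let $\cO$ be a complete discrete valuation ring of characteristic zero with residue field $k$ of characteristic $p>0$. Let $G$ be a finite group, $\mathfrak B$ a block of $\cO G$ with abelian defect group and abelian inertial quotient, and $\mathfrak C$ its Brauer correspondent. Suppose that $\mathfrak C$ has only one simple module up to isomorphism. If $\mathfrak B$ and $\mathfrak C$ are stably equivalent of Morita type, then they are Morita equivalent.
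\end{Theo}

Together with Rouquier's stable equivalence, this gives the following unconditional statement.

\begin{Koro}\label{cor1}
Let $\mathfrak B$ be a block of $\cO G$ with defect group $C_p\times C_p$. If its Brauer correspondent $\mathfrak C$ has only one simple module, then $\mathfrak B$ and $\mathfrak C$ are Morita equivalent over $\cO$. In particular, Brou\'e's conjecture holds for $\mathfrak B$.
\end{Koro}

These blocks have been studied in a series of papers. Benson and Green \cite{BG}, and Holloway and Kessar \cite{HK}, showed that the basic algebra of $k\otimes_{\cO}\mathfrak C$ is a quantum complete intersection. Kessar and Linckelmann \cite{KL} proved that $\mathfrak B$ has one simple module. Kessar \cite{Kessar} obtained the Morita equivalence over $k$ for $p=3$. For arbitrary odd $p$, Benson, Kessar and Linckelmann \cite{BKL} proved that the basic algebra of $k\otimes_{\cO}\mathfrak B$ is generated by at most $2\sqrt I$ elements, where $I$ is the inertial index. Corollary \ref{cor1} determines this algebra. Its proof does not use the classification of finite simple groups. For earlier results on stable equivalences involving group algebras of $p$-groups, we refer to \cite{Linckelmann1, CR, Rouquier2}. Both conjectures remain open in general, and we do not prove that the Morita equivalence in Corollary \ref{cor1} is splendid.

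The usual approach is to lift the given stable equivalence to a derived equivalence. This requires control of the images of the simple modules, and it is impossible for some local algebras \cite{Dugas}. Instead, we deform the stable equivalence until both algebras become semisimple. It is then described by an integer matrix, which turns out to have a very special shape. This shape shows that a trace map from $B$ to $A$ is, after a small correction, multiplicative. Several ingredients are known: the cohomological rigidity of subalgebras is due to Richardson \cite{Richardson}, the isometry of character lattices attached to a stable equivalence is due to Brou\'e \cite{Broue} and is also used in \cite{KL}, and the transfer of gradings is due to Rouquier \cite{Rouquier2}. We prove each of them in the form that we need.

The contents of the sections are as follows. Section \ref{sect2} collects facts on stable equivalences and twists. In Section \ref{sect3}, we lift stable equivalences to orders. The commutative case is treated in Section \ref{sect4}, and the proof of Theorem \ref{thm1} is completed in Section \ref{sect5}. Theorem \ref{thm2} and Corollary \ref{cor1} are proved in Section \ref{sect6}. The last section contains examples.

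\section{Preliminaries}\label{sect2}

In this section, we fix notation and prepare three lemmas.

All $k$-algebras are finite-dimensional, and modules are finitely generated left modules unless stated otherwise. Endomorphisms of a left module act on the right. Thus an $A$-$B$-bimodule structure on an $A$-module $M$ is the same as an algebra homomorphism $B\to\End_A(M)$.

Throughout, $\cO$ is a complete discrete valuation ring with uniformizer $\pi$, residue field $k$ and field of fractions $K$. Its characteristic is arbitrary, except when we deal with blocks. An \emph{order} is an $\cO$-algebra which is free of finite rank over $\cO$. The \emph{reduction} of an $\cO$-module is its quotient modulo $\pi$. Over an order, the Krull-Schmidt theorem holds, and an $\cO$-free module is projective if its reduction is projective.

An $A$-$B$-bimodule $M$ induces a \emph{stable equivalence of Morita type} if there is a $B$-$A$-bimodule $M'$ such that $M$ and $M'$ are projective on both sides, and
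$$M\otimes_BM'\simeq A\oplus P,\qquad M'\otimes_AM\simeq B\oplus Q$$
with projective bimodules $P$ and $Q$. The same definition is used for orders. If two indecomposable non-simple $k$-algebras are stably equivalent of Morita type and one of them is self-injective, then so is the other (see \cite{DM, Liu}).

\begin{Def}
A stable triple $(A,B,M)$ consists of indecomposable non-simple self-injective $k$-algebras $A$ and $B$, and an $A$-$B$-bimodule $M$ which induces a stable equivalence of Morita type.
\end{Def}

The following lemma is well known.

\begin{Lem}\label{unit}
Let $(A,B,M)$ be a stable triple and $N=\Hom_A(M,A)$. Then $N$ is projective on both sides, and the natural maps give split exact sequences of bimodules
$$0\lra B\stackrel{\eta}{\lra} N\otimes_AM\lra Q\lra 0,\qquad 0\lra P\lra M\otimes_BN\lra A\lra 0$$
with $P$ and $Q$ projective. Here $N\otimes_AM=\End_A(M)$.
\end{Lem}

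{\it Proof.} Clearly, $N$ is projective over $A$. It is the $k$-dual of the projective right $B$-module $\Hom_k(A,k)\otimes_AM$, so it is injective, and hence projective, over $B$. Thus the adjoint functors $M\otimes_B-$ and $N\otimes_A-$ pass to the stable categories. The first is an equivalence there, so $\eta\otimes_BY$ is a stable isomorphism for every $B$-module $Y$.

Embed $B$ into a projective bimodule $I$, and let $U$ be the cokernel of $B\to (N\otimes_AM)\oplus I$. This map splits on either side. Hence $U$ is projective on both sides and $U\otimes_BY$ is projective for all $Y$. For a simple module $S$ and a simple right module $S'$, we get
$$\Tor_1^{B\otimes B^{\rm op}}(U,S\otimes_kS')\simeq\Tor_1^B(S',U\otimes_BS)=0.$$
So $U$ is a projective bimodule, and $\eta$ is a stable isomorphism of bimodules. Since $B$ is an indecomposable non-projective bimodule, $\eta$ is a split monomorphism with projective cokernel. The second sequence is obtained in the same way, using a projective cover of the bimodule $A$. $\square$

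\medskip
Next, we recall twists of graded algebras (see \cite{Zhang}). Let $L$ be an abelian group and $\beta$ a bicharacter on $L$ with values in the units of the ground ring. If $A$ is an $L$-graded algebra, its \emph{twist} $A^{\beta}$ has the same underlying graded module and the product $a*a'=\beta(\deg a,\deg a')aa'$. Graded modules and bimodules are twisted by the same formula. For example, the quantum complete intersections are twists of the $\Z^s$-graded algebras $k[x_1,\dots,x_s]/(x_1^{a_1},\dots,x_s^{a_s})$.

\begin{Lem}\label{twist}
Let $L$ be a free abelian group of finite rank and $\beta:L\times L\to k^{\times}$ a bicharacter.

$(1)$ If an $L$-graded $k$-algebra $A$ is basic, indecomposable, non-simple and self-injective, then so is $A^{\beta}$. If $A$ is local, then so is $A^{\beta}$.

$(2)$ Let $(A,B,M)$ be a stable triple in which $A$ and $B$ are basic and $L$-graded, and $M$ is a graded bimodule. Then $(A^{\beta},B^{\beta},M^{\beta})$ is a stable triple.
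\end{Lem}

{\it Proof.} (1) The grading is an action of a torus. The torus preserves $\rad(A)$. Being connected, it acts trivially on $A/\rad(A)=k\times\cdots\times k$. Thus $\rad(A)$ is a nilpotent ideal of $A^{\beta}$ with the same quotient. Again by connectedness, a central idempotent of $A^{\beta}$ has degree zero, and so it is central in $A$. Finally, twisting is an equivalence of categories of graded modules, and a graded module is injective if and only if it is injective as a graded module.

(2) The sequences in Lemma \ref{unit} are graded. Taking the degree zero components of splittings, we see that they split as graded sequences. Twisting commutes with tensor products and takes graded free modules and bimodules to graded free ones. A graded module is projective if and only if it is a summand of a graded free module. Hence $M^{\beta}$ and $N^{\beta}$ define a stable equivalence of Morita type. $\square$

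\medskip
A commutative $k$-algebra is called \emph{smoothable} if it is the reduction of a commutative $k[[t]]$-order $\cA$ such that $k((t))\otimes\cA$ is separable. It is called \emph{Gorenstein} if it is self-injective. Local complete intersections are Gorenstein. We include a proof of the following standard fact.

\begin{Lem}\label{smooth}
A local complete intersection is smoothable.
\end{Lem}

{\it Proof.} Let $\mathfrak m$ be the maximal ideal of $k[[x_1,\dots,x_s]]$ and $\mathfrak a=(f_1,\dots,f_s)$. By Nakayama's lemma, changing the $f_i$ by elements of $\mathfrak m\mathfrak a$ does not change $\mathfrak a$. So we may assume that the $f_i$ are polynomials. We may then add $x_i^n$ to $f_i$ for a large $n$, so that $f_i-x_i^n$ has degree less than $n$. Choose monic separable polynomials $h_i\in k[x_i]$ of degree $n$. The algebra
$$k[t][x_1,\dots,x_s]/\big((1-t)f_i+th_i\mid 1\le i\le s\big)$$
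is free of rank $n^s$ over $k[t]$, since its relations have the leading terms $x_i^n$. Its fibre at $t=1$ is separable, and hence so is its generic fibre. Now we extend scalars to $k[[t]]$ and take the local factor at the origin. $\square$

\section{Lifting stable equivalences to orders}\label{sect3}

In this section, we show that a lifting of one algebra in a stable triple determines a lifting of the other.

\begin{Def}
A lift of a stable triple $(A,B,M)$ is a triple $(\cA,\cB,\cM)$, where $\cA$ and $\cB$ are orders with reductions $A$ and $B$, and $\cM$ is an $\cO$-free $\cA$-$\cB$-bimodule with reduction $M$.
\end{Def}

\begin{Lem}\label{liftseq}
Let $(\cA,\cB,\cM)$ be a lift of a stable triple and $\cN=\Hom_{\cA}(\cM,\cA)$. Then $\cM$ and $\cN$ are projective on both sides, and there are exact sequences of bimodules
$$0\lra\cB\lra\cN\otimes_{\cA}\cM\lra\cQ\lra0,\qquad 0\lra\cP\lra\cM\otimes_{\cB}\cN\lra\cA\lra0$$
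with $\cP$ and $\cQ$ projective. In particular, $\End_{\cA}(\cM)\simeq\cB\oplus\cQ$ as $\cB$-bimodules.
\end{Lem}

{\it Proof.} The bimodule $\cM$ is projective on both sides because $M$ is. So $\cN$ is $\cO$-free with reduction $N$, and it is projective on both sides as well. The two natural maps reduce to those in Lemma \ref{unit}. Hence the first is injective with $\cO$-free cokernel, and the second is surjective. The reductions of $\cP$ and $\cQ$ are the projective bimodules $P$ and $Q$. $\square$

\begin{Prop}\label{lift}
Let $(A,B,M)$ be a stable triple with $A$ local, and let $\cA$ be an order with reduction $A$.

$(1)$ There is a lift $(\cA,\cB,\cM)$.

$(2)$ If $(\cA,\cB',\cM')$ is another lift, then $\cB'\simeq\cB$.

$(3)$ Suppose that $\cA$, $B$ and the bimodule $M$ are graded by an abelian group, and that $M$ has a homogeneous $A$-basis. Then the lift can be chosen graded.
\end{Prop}

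{\it Proof.} The $A$-module $M$ is free. Let $\cM$ be a free $\cA$-module with reduction $M$, and put $\cE=\End_{\cA}(\cM)$ and $E=\End_A(M)$. We regard $B$ as a subalgebra of $E$. By Lemma \ref{unit}, the bimodule $E/B$ is projective. It is therefore injective, and we have
$$H^1(B,E/B)=0=H^2(B,E/B)\eqno(*)$$
for the Hochschild cohomology.

(1) Write $\cE_n=\cE/\pi^n\cE$. Suppose that $\cB_n\subseteq\cE_n$ is an $\cO/\pi^n$-direct summand which is closed under multiplication and has reduction $B$. Choose a direct summand $W$ of $\cE_{n+1}$ lifting $\cB_n$. The multiplication map $W\times W\to\cE_{n+1}/W$ takes values in $\pi^n(\cE_{n+1}/W)\simeq E/B$. So it induces a bilinear map $f:B\times B\to E/B$. Associativity in $\cE_{n+1}$ gives
$$f(b,b')b''+f(bb',b'')=bf(b',b'')+f(b,b'b'').$$
By $(*)$, there is a linear map $g:B\to E$ with
$$f(b,b')\equiv bg(b')-g(bb')+g(b)b'\pmod B.$$
Denote by $\bar w$ the reduction of $w$. Then $\cB_{n+1}=\{w-\pi^ng(\bar w)\mid w\in W\}$ is a direct summand which lifts $\cB_n$ and is closed under multiplication.

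In the limit, we obtain an $\cO$-direct summand $\cB$ of $\cE$ which is closed under multiplication and has reduction $B$. It contains an idempotent lifting $1$, and such an idempotent of $\cE$ equals $1$. Hence $(\cA,\cB,\cM)$ is a lift.

(2) We may identify the $\cA$-modules $\cM'$ and $\cM$ compatibly with their reductions. By Lemma \ref{liftseq}, $\cB'$ becomes a subalgebra and an $\cO$-direct summand of $\cE$ with reduction $B$. Suppose that $\cB$ and $\cB'$ agree modulo $\pi^n$. Then the image of $\cB'$ in $\cE_{n+1}$ has the form $\{w+\pi^ng(\bar w)\mid w\in\cB_{n+1}\}$. Since this image is a subalgebra, $g$ induces a derivation $B\to E/B$. By $(*)$, the derivation is inner. So $\cB'$ agrees with $\cB$ modulo $\pi^{n+1}$ after conjugation by an element of $1+\pi^n\cE$. The product of these elements converges, and conjugates $\cB'$ to $\cB$.

(3) We take $\cM$ graded free, and choose $W$ graded at each step of (1). Then $f$ has degree zero, and we may replace $g$ by its component of degree zero. $\square$

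\section{Stable equivalences and commutative algebras}\label{sect4}

In this section, we prove the commutative case of Theorem \ref{thm1}. We obtain a formula for the isomorphism, which will be essential later.

Let $(\cA,\cB,\cM)$ be a lift of a stable triple with $\cA$ commutative. Then $\cA$ is local and $\cM$ is free over $\cA$. For $b\in\cB$, let $\tr_{\cA}(b)\in\cA$ be the trace of $b$ as an $\cA$-linear endomorphism of $\cM$. Let $\Tr(b)\in\cO$ be the trace of multiplication by $b$ on $\cB$. We use the same notation over $k$.

\begin{Theo}\label{comm}
Let $(\cA,\cB,\cM)$ be a lift of a stable triple $(A,B,M)$. Suppose that $\cA$ is commutative, $K\otimes\cA$ is separable and $B$ is basic. Then there are $\varepsilon\in\{1,-1\}$ and $c\in\Z$ such that
$$\psi:\cB\lra\cA,\qquad b\longmapsto\varepsilon\big(\tr_{\cA}(b)-c\,\Tr(b)\big),$$
is an isomorphism of $\cO$-algebras.
\end{Theo}

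{\it Proof.} We keep the notation of Lemma \ref{liftseq} and put $\cE=\End_{\cA}(\cM)$, a matrix algebra over $\cA$. A subscript indicates extension of scalars.

\smallskip
{\it Step $1$. Reduction to the split case.} Let $F$ be an algebraic closure of $K$. The algebra $\cE_F=\cB_F\oplus\cQ_F$ is semisimple, and it is projective over $\cB_F$. Every $\cB_F$-module $Y$ is a summand of $\cE_F\otimes_{\cB_F}Y$, and so it is projective. Thus $\cB_F$ is semisimple. Hence $\cA$ and $\cB$ become split semisimple over a finite extension of $K$. Its valuation ring is complete, has residue field $k$, and is free over $\cO$. Since $\psi$ commutes with extension of scalars, we may assume that $\cA_K=K^d$ and that $\cB_K$ is split semisimple. Here $d=\dim_kA\ge2$.

\smallskip
{\it Step $2$. The matrix of $\cM$.} Let $S_1,\dots,S_n$ be the simple $\cB_K$-modules. We identify the Grothendieck groups of $\cA_K$ and $\cB_K$ with $\Z^d$ and $\Z^n$, with their standard scalar products. The standard basis vectors are denoted by $u_i$. Let $X$ be the $d\times n$ matrix of the functor $\cM_K\otimes_{\cB_K}-$. Its adjoint $\cN_K\otimes_{\cA_K}-$ has the matrix $X^t$.

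The class of $\cA_K$ is the column $\one$ with all entries $1$, and we put $J=\one\one^t$. Let $1=e_1+\cdots+e_{\ell}$ be a decomposition into primitive orthogonal idempotents of $\cB$. The class of $\cB_Ke_a$ is the column $\varphi_a=(\dim e_aS_j)_j$, which is non-zero and has non-negative entries. Let $\Phi$ be the subgroup of $\Z^n$ generated by the $\varphi_a$.

The bimodule $\cP$ is free, say of rank $r$. The bimodule $\cQ$ is a sum of bimodules $\cB e_a\otimes_{\cO}e_b\cB$, say with multiplicities $m_{ab}$. Lemma \ref{liftseq} gives
$$XX^t=I_d+rJ,\qquad X^tX=I_n+\sum_{a,b}m_{ab}\,\varphi_a\varphi_b^t.\eqno(1)$$
Since $\cM$ and $\cN$ are projective as left modules, we also have
$$X\Phi\subseteq\Z\one,\qquad X^t\one\in\Phi.\eqno(2)$$
Put $L_A=\one^{\perp}\subseteq\Z^d$ and $L_B=\Phi^{\perp}\subseteq\Z^n$. By (2), $X^t$ maps $L_A$ into $L_B$, and $X$ maps $L_B$ into $L_A$. By (1), these two maps are mutually inverse isometries.

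We record two further consequences. Suppose $y\in\Z^n$ is orthogonal to $L_B$. Then $Xy$ is orthogonal to $L_A$, so $Xy\in\Z\one$ and $X^tXy\in\Phi$. Since $X^tXy-y\in\Phi$ by (1), we conclude that
$$L_B^{\perp}=\Phi.\eqno(3)$$
Next, put $w=\sum_{a,b} m_{ab}\dim_k(e_bBe_a)$. Taking traces in (1), we find $d+rd=n+w$. The functors $M\otimes_B-$ and $N\otimes_A-$ also induce maps between the Grothendieck groups of projective $B$-modules and projective $A$-modules. Their two composites have the traces $1+rd$ and $\ell+w$, and these are equal. Hence
$$\ell-1=n-d.\eqno(4)$$

\smallskip
{\it Step $3$. No coordinate vanishes on $L_B$.} The commutative self-injective algebra $A$ is symmetric, and a lift of a symmetrizing form makes $\cA$ a symmetric order. So $\cE$ is symmetric. Writing $(-)^{\vee}$ for the $\cO$-dual, we get $\cB\oplus\cQ\simeq\cB^{\vee}\oplus\cQ^{\vee}$ as $\cB$-bimodules. The bimodule $\cQ^{\vee}$ is projective because its reduction is, while $\cB$ is indecomposable and not projective. By the Krull-Schmidt theorem, $\cB\simeq\cB^{\vee}$.

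Let $\tau$ be a symmetrizing form of $\cB$. We write $\tau=\sum_j\theta_j\chi_j$, where $\theta_j\in K$ and $\chi_j$ is the character of $S_j$. Suppose that the $j$-th coordinate vanishes on $L_B$. By (3), we have $u_j=\sum_an_a\varphi_a$ with integers $n_a$. Since $\tau(e_a)=\sum_i\theta_i\dim(e_aS_i)$, it follows that
$$\theta_j=\sum_an_a\tau(e_a)\in\cO.$$
Let $z_j$ be the central primitive idempotent of $\cB_K$ belonging to $S_j$. Then $\tau(z_jb)=\theta_j\chi_j(b)\in\cO$ for all $b\in\cB$. As $\cB$ is self-dual with respect to $\tau$, we get $z_j\in\cB$. Moreover, $z_j\ne1$, because $L_B\neq0$ forces $n\ge2$. This contradicts the indecomposability of $B$.

\smallskip
{\it Step $4$. The shape of $X$.} We argue as in the theory of exceptional characters. The vectors $v_i=X^t(u_i-u_d)$ with $1\le i<d$ form a basis of $L_B$. They satisfy $v_i\cdot v_i=2$ and $v_i\cdot v_j=1$ for $i\ne j$. So their supports are two-element sets, any two of which meet in exactly one element. By Step 3, these supports cover $\{1,\dots,n\}$.

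Either all the supports have an element in common, or there are three of them and they form a triangle. In the second case, $n=3$ and $L_B$ has rank $3$, which is impossible since $\Phi\ne0$. So we are in the first case, and $n=d$. After renumbering the $S_j$, we have $v_i=\varepsilon_iu_i-\varepsilon_du_d$ with signs $\varepsilon_1,\dots,\varepsilon_d$.

By (4), $\ell=1$, that is, $\cB$ is local. By (3), $\varphi_1=\pm(\varepsilon_1,\dots,\varepsilon_d)^t$. But the entries of $\varphi_1$ are the dimensions of the $S_j$. Hence $\cB_K=K^d$, and all $\varepsilon_i$ are equal to one sign $\varepsilon$. Now $L_B=L_A$, and both $X$ and $X^t$ act on this lattice as multiplication by $\varepsilon$. Thus $X-\varepsilon I_d$ has constant rows and constant columns. This means that
$$X=\varepsilon I_d+cJ\qquad\mbox{for some } c\in\Z.$$

\smallskip
{\it Step $5$. The isomorphism.} With the numbering of Step 4, both $\cA$ and $\cB$ are $\cO$-subalgebras of $K^d$. The entry $X_{ij}$ is the dimension of the component of $\cM_K$ on which $\cA_K$ acts through its $i$-th coordinate and $\cB_K$ acts through its $j$-th coordinate. For $b=(b_j)\in\cB$, we obtain
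$$\tr_{\cA}(b)=\Big(\sum_jX_{ij}b_j\Big)_i=\varepsilon b+c\,\Tr(b).$$
Since $\tr_{\cA}(b)\in\cA$ and $\Tr(b)\in\cO$, this shows that $\cB\subseteq\cA$ and that $\psi$ is the inclusion map. The bimodule $\cM$ is also free over the commutative local ring $\cB$. So the same computation with the two sides exchanged gives $\cA\subseteq\cB$. $\square$

\medskip
Combining this with the previous section, we get the following corollary.

\begin{Koro}\label{commk}
Let $(A,B,M)$ be a stable triple with $A$ commutative and smoothable, and $B$ basic. Then, for some $\varepsilon\in\{1,-1\}$ and $c\in\Z$, the map $b\mapsto\varepsilon(\tr_A(b)-c\,\Tr(b))$ is an isomorphism of algebras from $B$ to $A$.
\end{Koro}

{\it Proof.} Take $\cO=k[[t]]$ and a commutative order $\cA$ with reduction $A$ such that $K\otimes\cA$ is separable. By Proposition \ref{lift}, there is a lift $(\cA,\cB,\cM)$. Now we reduce the isomorphism of Theorem \ref{comm} modulo $t$. $\square$

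\medskip
{\it Remark.} On $\rad(B)$, the isomorphism is simply $\pm\tr_A$. The deformation serves only to prove that this map is multiplicative and bijective. In particular, the isomorphism respects any grading of the triple $(A,B,M)$, even if the deformation does not.

\section{Stable equivalences and twists}\label{sect5}

In this section, we reduce quantum complete intersections to the commutative case. For this, we have to twist $B$ together with $A$, and so we need a grading on $B$. The following lemma is a version of Rouquier's transfer of gradings \cite{Rouquier2}.

\begin{Lem}\label{grading}
Let $(A,B,M)$ be a stable triple with $A$ local and $\Z^s$-graded. Then there are a free abelian group $L\supseteq\Z^s$ of finite rank and $L$-gradings on $B$ and $M$ such that $M$ is a graded bimodule.
\end{Lem}

{\it Proof.} The grading is an action of the torus $T=(k^{\times})^s$ on $A$. As before, we regard $B$ as a subalgebra of $E=\End_A(M)$. Consider the linear algebraic group
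$$H=\{(t,g)\in T\times {\rm GL}_k(M)\mid g(am)=t(a)g(m)\mbox{ for all } a\in A,\ m\in M\}.$$
Since $M$ is free over $A$, the projection $H\to T$ is surjective. Its kernel is the connected group $E^{\times}$. Hence $H$ is connected. It acts on the algebra $E$ by conjugation.

Let $V$ be the closed subscheme of a Grassmannian which parametrizes the subspaces of $E$ of dimension $\dim B$ that are closed under multiplication. The tangent space of $V$ at $B$ is the space of derivations $B\to E/B$. By $(*)$, all of them are inner. So the orbit map $E^{\times}\to V$ is surjective on tangent spaces at $1$, and
$$\dim(E^{\times}\cdot B)\ge\dim T_BV\ge\dim(H\cdot B).$$
Thus $E^{\times}\cdot B$ is open in the irreducible variety $H\cdot B$. As $E^{\times}$ is normal in $H$, every $E^{\times}$-orbit in $H\cdot B$ is open. Therefore there is only one such orbit.

It follows that the stabilizer of $B$ in $H$ maps onto $T$. By \cite[11.14]{Borel}, a maximal torus $T'$ of this stabilizer also maps onto $T$. The torus $T'$ acts compatibly on $A$, $B$ and $M$, and we take for $L$ its character group. $\square$

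\begin{Theo}\label{twisted}
Let $C\ne k$ be a $\Z^s$-graded commutative local algebra which is Gorenstein and smoothable, and let $A=C^{\beta}$ for a bicharacter $\beta$ on $\Z^s$. Let $(A,B,M)$ be a stable triple with $B$ basic. Then there are $\Z^s$-gradings on $B$ and $M$ such that $M$ is a graded bimodule and $B\simeq A$ as graded algebras.
\end{Theo}

{\it Proof.} By Lemma \ref{twist}(1), $A$ is local. We choose $L$-gradings as in Lemma \ref{grading}. The map $\Z^s\otimes\Z^s\to L\otimes L$ is injective and $k^{\times}$ is divisible. So $\beta^{-1}$ extends to a bicharacter $\gamma$ on $L$. By Lemma \ref{twist}, $(C,B^{\gamma},M^{\gamma})$ is a stable triple and $B^{\gamma}$ is basic. Corollary \ref{commk} gives an isomorphism
$$\psi:B^{\gamma}\lra C,\qquad b\longmapsto\varepsilon(\tr_C(b)-c\,\Tr(b)).$$

Let $b$ be homogeneous. Computing in a homogeneous $C$-basis of $M^{\gamma}$, we see that $\tr_C(b)$ is homogeneous of the same degree as $b$. Also, $\Tr(b)=0$ unless $b$ has degree zero. Hence $\psi$ is an isomorphism of graded algebras. Twisting by $\gamma^{-1}$, we obtain a graded isomorphism $B\simeq A$.

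In particular, the degrees of $B$ lie in $\Z^s$. So $M$ is a direct sum of graded bimodules, each of which has its degrees in one coset of $\Z^s$. After shifting these summands, $M$ is $\Z^s$-graded. $\square$

\medskip
{\it Proof of Theorem \ref{thm1}.} We may assume that $B$ is basic. It is not simple, since its stable category is non-zero. So $B$ is self-injective, and we have a stable triple $(A,B,M)$. By Lemma \ref{smooth}, Corollary \ref{commk} applies if $A$ is a local complete intersection, and Theorem \ref{twisted} applies if $A$ is a quantum complete intersection. In both cases $B\simeq A$. $\square$

\section{Blocks with one simple module}\label{sect6}

The $\Z^s$-grading of a quantum complete intersection need not lift to a block over $\cO$. However, the twist depends only on a finite quotient of $\Z^s$, and the grading by this quotient does lift. The following proposition shows that this is enough.

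\begin{Prop}\label{orders}
Let $\cC$ be a commutative order, graded by an abelian group $\Lambda$, such that $K\otimes\cC$ is separable and the reduction $C\ne k$ is a local complete intersection. Suppose that the $\Lambda$-grading of $C$ is obtained from a $\Z^s$-grading through a homomorphism $\Z^s\to\Lambda$. Let $\beta:\Lambda\times\Lambda\to\cO^{\times}$ be a bicharacter and $\cA=\cC^{\beta}$. If $(\cA,\cB,\cM)$ is a lift of a stable triple $(A,B,M)$ with $B$ basic, then $\cB\simeq\cA$.
\end{Prop}

{\it Proof.} The algebra $A$ is the twist of $C$ by the bicharacter on $\Z^s$ induced by $\beta$. By Theorem \ref{twisted}, the triple $(A,B,M)$ is $\Z^s$-graded, and so $M$ has a homogeneous $A$-basis. We pass to the induced $\Lambda$-gradings. By Proposition \ref{lift}, there is a $\Lambda$-graded lift $(\cA,\cB',\cM')$, and $\cB'\simeq\cB$.

We twist this lift by $\beta^{-1}$. By Lemma \ref{twist}, applied with $L=\Z^s$, the result is again a lift of a stable triple of basic algebras. Its first member is $\cC$. So Theorem \ref{comm} gives an isomorphism $(\cB')^{\beta^{-1}}\simeq\cC$. As in the proof of Theorem \ref{twisted}, its formula shows that it is graded. Twisting by $\beta$ yields $\cB'\simeq\cA$. $\square$

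\medskip
From now on, $\cO$ is as in Theorem \ref{thm2}. Let $\mathfrak B$ be a block of $\cO G$ with abelian defect group $D$ and inertial quotient $E$. Thus $E$ is a $p'$-subgroup of ${\rm Aut}(D)$. By K\"ulshammer's theorem \cite{Kulshammer}, the Brauer correspondent $\mathfrak C$ is Morita equivalent to a twisted group algebra $\cO_{\alpha}(D\rtimes E)$, where $\alpha$ is a $2$-cocycle of $E$ whose values are $p'$-roots of unity. So $\mathfrak C$ has one simple module if and only if $k_{\alpha}E$ is a simple algebra.

\medskip
{\it Proof of Theorem \ref{thm2}.} We may assume $D\ne1$. We first describe the basic algebra of $\mathfrak C$, following the idea of \cite{BG, HK}.

Since $E$ is abelian, we may choose $\alpha$ to be a bicharacter. Let $(u_g)_{g\in E}$ be the standard basis of $\cO_{\alpha}E$, and write $u_hu_gu_h^{-1}=\langle h,g\rangle u_g$. This pairing is non-degenerate because $k_{\alpha}E$ is simple, and $\cO_{\alpha}E$ is a full matrix algebra over $\cO$. Hence $\cO_{\alpha}(D\rtimes E)$ is a full matrix algebra over the centralizer $\cA$ of $\cO_{\alpha}E$.

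Put $\Lambda=\Hom(E,\cO^{\times})$. The eigenspaces of $E$ define a $\Lambda$-grading of $\cC=\cO D$. For $\lambda\in\Lambda$, let $g_{\lambda}\in E$ be the element with $\langle h,g_{\lambda}\rangle=\lambda(h)^{-1}$ for all $h\in E$. Then $\cA=\bigoplus_{\lambda}\cC_{\lambda}u_{g_{\lambda}}$. For $a\in\cC_{\lambda}$ and $a'\in\cC_{\mu}$, we have
$$(au_{g_{\lambda}})(a'u_{g_{\mu}})=\beta(\lambda,\mu)\,aa'u_{g_{\lambda\mu}},\qquad\mbox{where }\ \beta(\lambda,\mu)=\mu(g_{\lambda})\alpha(g_{\lambda},g_{\mu}).$$
Thus $\cA\simeq\cC^{\beta}$ for the bicharacter $\beta$.

Since $E$ is a $p'$-group, $D$ is a direct product of $E$-stable homocyclic subgroups. In the group algebra over $k$ of each factor, we choose an $E$-stable complement of $\rad^2$ in $\rad$, and a basis of this complement consisting of eigenvectors. This gives a presentation
$$kD=k[x_1,\dots,x_s]/(x_1^{p^{n_1}},\dots,x_s^{p^{n_s}})$$
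in which the $x_i$ are $\Lambda$-homogeneous. Moreover, $KD$ is separable. So $\cC$ satisfies the hypotheses of Proposition \ref{orders}.

Let $\cB$ be a basic algebra of $\mathfrak B$. By assumption, there is a bimodule $\cM$ inducing a stable equivalence of Morita type between $\cA$ and $\cB$. The reductions of $\cA$ and $\cB$ are indecomposable, non-simple and symmetric. Hence $(\cA,\cB,\cM)$ is a lift of a stable triple, and Proposition \ref{orders} gives $\cB\simeq\cA$. $\square$

\medskip
For Corollary \ref{cor1}, we need the following theorem of Rouquier (see \cite[Section 6]{Rouquier1} and \cite[Appendix]{Linckelmann2}): \emph{A block of $\cO G$ with defect group $C_p\times C_p$ is stably equivalent of Morita type to its Brauer correspondent.} In these references, the equivalence is given by a bounded complex of bimodules. A bimodule is obtained from it by the usual truncation of a projective resolution, as in \cite{Rickard}.

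\medskip
{\it Proof of Corollary \ref{cor1}.} By Rouquier's theorem and Theorem \ref{thm2}, it remains to see that $E$ is abelian. This is known from \cite{KL}, and we include an argument.

We have $E\subseteq{\rm GL}_2(k)$, and $k_{\alpha}E$ is simple. Let $Z$ be the cyclic group of scalar matrices in $E$. The group $E$ permutes the $|Z|$ primitive idempotents of the commutative algebra $k_{\alpha}Z$ through a homomorphism $E\to\Hom(Z,k^{\times})$. Let $E_0\supseteq Z$ be its kernel. Since $k_{\alpha}E$ is simple, the action is transitive. So $E/E_0$ is cyclic of order $|Z|$. Cutting $k_{\alpha}E$ by one of the idempotents, we get a simple twisted group algebra of $E_0/Z$.

A finite $p'$-subgroup of ${\rm PGL}_2(k)$ is cyclic, dihedral, or of order $12$, $24$ or $60$. The order of $E_0/Z$ is a square. Further, if a group has a cyclic subgroup of index $i$, then the simple modules of its twisted group algebras have dimension at most $i$. Hence $E_0/Z$ is trivial or a Klein four-group. In the first case, $E/Z$ is cyclic and $E$ is abelian.

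In the second case, $E/Z$ lies in the normalizer $S_4$ of the Klein four-group, and therefore $|Z|\le3$. Lifts of two generators of this four-group anticommute, so $|Z|=2$. Then $E$ has order $16$, its centre is $Z$, and $E/Z$ is dihedral of order $8$. Such a group has maximal class, and so it has a cyclic subgroup of index $2$. This contradicts $k_{\alpha}E\simeq M_4(k)$. $\square$

\section{Examples}

We end with three examples, which illustrate the trace formula, the application to blocks, and the role of the hypothesis on simple modules.

\medskip
{\parindent=0pt\bf Example 1.} Let $A$ be a local complete intersection of dimension $d\ge3$, and let $M$ be the kernel of the multiplication $A\otimes_kA\to A$. Then $(A,A,M)$ is a stable triple, and $M\otimes_A-$ induces the syzygy functor. As $M$ is free of rank $d-1$, it is not a Morita bimodule. The defining exact sequence gives
$$X=J-I_d,\qquad \tr_A(b)=\Tr(b)-b.$$
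So $\varepsilon=-1$ and $c=1$, and the isomorphism of Corollary \ref{commk} is the identity. Thus the Morita equivalence in Theorem \ref{thm1} need not induce the given stable equivalence.

\medskip
{\parindent=0pt\bf Example 2.} Let $e>1$ be a divisor of $p-1$. Let $E=C_e\times C_e$ act on $D=C_p\times C_p$ by diagonal matrices, and let $\alpha$ be a cocycle with $k_{\alpha}E\simeq M_e(k)$. In the notation of Section \ref{sect6}, we have $\beta(\lambda,\mu)\beta(\mu,\lambda)^{-1}=\langle g_{\lambda},g_{\mu}\rangle^{-1}$. Hence the basic algebra of $k_{\alpha}(D\rtimes E)$ is
$$A=k\langle x,y\rangle/(x^p,\ y^p,\ yx-qxy),$$
where $q$ is a primitive $e$-th root of unity. By Corollary \ref{cor1}, every block of a finite group with these data $D$, $E$ and $\alpha$ has the basic algebra $A$ over $k$. So this basic algebra has two generators and Loewy length $2p-1$. The bound of \cite{BKL} on the number of generators is $2e$, and the case treated in \cite{Kessar} is $p=3$, $e=2$.

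\medskip
{\parindent=0pt\bf Example 3.} Let $p=2$. The principal block of the alternating group $A_5$ has defect group $C_2\times C_2$ and inertial quotient $C_3$. It is stably equivalent of Morita type to its Brauer correspondent $\cO A_4$, which has three simple modules. The Cartan matrices of the two blocks have the diagonal entries $4,2,2$ and $2,2,2$, so the blocks are not Morita equivalent. Hence the hypothesis on the number of simple modules cannot be omitted from Theorem \ref{thm2}.

{\small
\begin{thebibliography}{99}

\bibitem{Asashiba} H. Asashiba, On a lift of an individual stable equivalence to a standard derived equivalence for representation-finite self-injective algebras. \emph{Algebr. Represent. Theory} \textbf{6} (2003), 427--447.

\bibitem{ARS} M. Auslander, I. Reiten and S. O. Smal\o, \emph{Representation theory of Artin algebras}. Cambridge University Press, 1995.

\bibitem{BG} D. J. Benson and E. L. Green, Non-principal blocks with one simple module. \emph{Q. J. Math.} \textbf{55} (2004), 1--11.

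\bibitem{BKL} D. J. Benson, R. Kessar and M. Linckelmann, On blocks of defect two and one simple module, and Lie algebra structure of $HH^1$. \emph{J. Pure Appl. Algebra} \textbf{221} (2017), 2953--2973.

\bibitem{Borel} A. Borel, \emph{Linear algebraic groups}. Second edition, Springer, 1991.

\bibitem{Broue} M. Brou\'e, Equivalences of blocks of group algebras. In: \emph{Finite-dimensional algebras and related topics}, Kluwer, 1994, 1--26.

\bibitem{CR} J. F. Carlson and R. Rouquier, Self-equivalences of stable module categories. \emph{Math. Z.} \textbf{233} (2000), 165--178.

\bibitem{CLLX} P. Chen, N. Li, Y. Liu and B. Xing, Brauer graph algebras are closed under stable equivalence of Morita type. arXiv:2608.14253.

\bibitem{Dugas} A. Dugas, Stable auto-equivalences for local symmetric algebras. \emph{J. Algebra} \textbf{449} (2016), 22--49.

\bibitem{DM} A. Dugas and R. Mart\'{\i}nez-Villa, A note on stable equivalences of Morita type. \emph{J. Pure Appl. Algebra} \textbf{208} (2007), 421--433.

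\bibitem{HK} M. Holloway and R. Kessar, Quantum complete rings and blocks with one simple module. \emph{Q. J. Math.} \textbf{56} (2005), 209--221.

\bibitem{HX} W. Hu and C. C. Xi, Almost $\mathcal D$-split sequences and derived equivalences. Preprint, arXiv, 2008.

\bibitem{Kessar} R. Kessar, On blocks stably equivalent to a quantum complete intersection of dimension $9$ in characteristic $3$ and a case of the abelian defect group conjecture. \emph{J. London Math. Soc.} \textbf{85} (2012), 491--510.

\bibitem{KL} R. Kessar and M. Linckelmann, On stable equivalences and blocks with one simple module. \emph{J. Algebra} \textbf{323} (2010), 1607--1621.

\bibitem{Kulshammer} B. K\"ulshammer, Crossed products and blocks with normal defect groups. \emph{Comm. Algebra} \textbf{13} (1985), 147--168.

\bibitem{Linckelmann1} M. Linckelmann, Stable equivalences of Morita type for self-injective algebras and $p$-groups. \emph{Math. Z.} \textbf{223} (1996), 87--100.

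\bibitem{Linckelmann2} M. Linckelmann, Trivial source bimodule rings for blocks and $p$-permutation equivalences. \emph{Trans. Amer. Math. Soc.} \textbf{361} (2009), 1279--1316.

\bibitem{Liu} Y. Liu, Summands of stable equivalences of Morita type. \emph{Comm. Algebra} \textbf{36} (2008), 3778--3782.

\bibitem{Richardson} R. W. Richardson, A rigidity theorem for subalgebras of Lie and associative algebras. \emph{Illinois J. Math.} \textbf{11} (1967), 92--110.

\bibitem{Rickard} J. Rickard, Derived equivalences as derived functors. \emph{J. London Math. Soc.} \textbf{43} (1991), 37--48.

\bibitem{Rouquier1} R. Rouquier, Block theory via stable and Rickard equivalences. In: \emph{Modular representation theory of finite groups}, de Gruyter, 2001, 101--146.

\bibitem{Rouquier2} R. Rouquier, Automorphismes, graduations et cat\'egories triangul\'ees. \emph{J. Inst. Math. Jussieu} \textbf{10} (2011), 713--751.

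\bibitem{Zhang} J. J. Zhang, Twisted graded algebras and equivalences of graded categories. \emph{Proc. London Math. Soc.} \textbf{72} (1996), 281--311.

\end{thebibliography}}

\end{document}
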